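# Zimmer's conjecture for area-preserving homeomorphisms of surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a countable group with Kazhdan's property (T) act by homeomorphisms on a closed surface, preserving a probability measure of full support. We prove that the action has finite image if and only if its image in the mapping class group is finite. Consequently, every action of a lattice in a higher-rank simple Lie group by area-preserving homeomorphisms of a compact surface has finite image. The same holds for every Kazhdan group on orientable surfaces of genus at most two. No differentiability is assumed, and the group may be torsion-free.

## 1. Introduction

An action is *finite* if its image in the homeomorphism group is finite.

### Known results

Ye [Y1] conjectured that every action of $\mathrm{SL}_n(\mathbb Z)$, $n\ge3$, by homeomorphisms on a closed aspherical manifold of dimension less than $n$ is finite. This is an instance of the topological form of Zimmer's program, which predicts that higher-rank lattices have only finite actions on manifolds of small dimension.

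In dimension one, the topological problem was settled by Witte [Wi] and Deroin–Hurtado [DH]. In higher dimensions there are results for spheres (Bridson–Vogtmann [BV]), nilmanifolds (Ye [Y1]), and the other special manifolds surveyed in [Y2]. They concern the full group $\mathrm{SL}_n(\mathbb Z)$ and rest mostly on its torsion. For torsion-free lattices acting on surfaces much less is known. Shi [Sh] excluded minimal distal actions of lattices in $\mathrm{SL}_n(\mathbb R)$, $n\ge 3$.

For diffeomorphisms, Zimmer conjectured that every smooth area-preserving action of a Kazhdan group on a closed surface is finite. The main results are these.

- Zimmer [Z2] proved that such actions have discrete spectrum.
- Polterovich [Po] and Franks–Handel [FH] proved finiteness for nonuniform higher-rank lattices.
- Brown–Fisher–Hurtado [BFH] and Brown–Damjanović–Zhang [BDZ] proved finiteness for area-preserving $C^1$ actions of lattices in higher-rank simple groups.
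- Lee and Miller [LM] recently proved Zimmer's surface conjecture, for measure-preserving $C^9$ actions of arbitrary Kazhdan groups.

All of these proofs use derivatives.

### New results

Write $\mathrm{Mod}(S)=\pi_0\mathrm{Homeo}(S)$.

**Theorem A.** *Let a countable group $\Gamma$ with property (T) act by homeomorphisms on a closed connected surface $S$, preserving a Borel probability measure of full support. If the image of $\Gamma$ in $\mathrm{Mod}(S)$ is finite, then the action is finite.*

**Corollary B.** *Let $\Gamma$ act by homeomorphisms on a compact connected surface $S$, possibly with boundary, preserving a Borel probability measure of full support. The action is finite in each of the following cases.*

1. *$\Gamma$ is a lattice in a connected semisimple Lie group with finite centre, all of whose simple factors have real rank at least two. For example, $\Gamma$ may be any finite-index subgroup of $\mathrm{SL}_n(\mathbb Z)$, $n\ge 3$.*
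2. *$\Gamma$ is any countable group with property (T), and $S$ is orientable of genus at most two.*

Part 1 is the volume-preserving Zimmer conjecture in dimension two, in regularity $C^0$. It includes the measure-preserving case of Ye's conjecture for surfaces. To my knowledge it is new already for congruence subgroups of $\mathrm{SL}_n(\mathbb Z)$, however large $n$ is, acting on the disc. For general Kazhdan groups, Theorem A appears to be new even for $C^r$ diffeomorphisms with $1\le r<9$.

The support hypothesis holds whenever the supports of the invariant probability measures have dense union. It therefore covers actions with dense finite orbits and, by [Fu], all distal actions.

Some hypothesis on measures is needed, since $\mathrm{SL}_3(\mathbb Z)$ acts on $S^2$. We do not settle the topological conjecture for actions without an invariant measure of full support. Nor do we remove the hypothesis on $\mathrm{Mod}(S)$ for general Kazhdan groups in genus at least three.

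### Method

We construct a second surface, on which $\Gamma$ acts through a compact group.

Property (T) trivializes the braiding of finite random configurations of points of $S$. This forces every ergodic invariant measure to have discrete spectrum (§3). We then choose a compactification $B$ of $\Gamma$ and consider the space $M$ of measurable equivariant maps $B\to S$. It is compact, and $B$ acts on it by right translation (§4).

Straightening triangulations turns the trivialized braids into almost equivariant random homeomorphisms of $S$. These give copies of $S$ converging to $M$ (§5). The spectral gap prevents the copies from folding or pinching, so $M$ is a surface (§6). The classical theory of compact groups acting on surfaces then finishes the proof (§7).

Braid cocycles of area-preserving maps were used, for other purposes, by Gambaudo and Ghys [GG].

## 2. Three consequences of property (T)

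Throughout, $\Gamma$ is a countable group with property (T). A *$\Gamma$-space* is a standard probability space with a measure-preserving action of $\Gamma$. Maps on such spaces are measurable, and identities between them hold almost everywhere.

Fix a finite symmetric set $Q\subset\Gamma$ and $C>0$ such that, in every unitary representation,
$$\|\xi-\xi_0\|^2\le C\sum_{s\in Q}\|s\xi-\xi\|^2, \tag{1}$$
where $\xi_0$ is the projection of $\xi$ to the invariant vectors [BHV].

**Lemma 2.1.** *Let $(Y,m)$ be an ergodic $\Gamma$-space and $c:Y\to I$ a map to a countable set. Then $c$ takes some value on a set of measure at least*
$$1-2C\sum_{s\in Q}m\{y:c(sy)\ne c(y)\}.$$

*Proof.* Apply (1) to $y\mapsto\delta_{c(y)}$ in $L^2(Y;\ell^2I)$. With $m_i=m(c^{-1}(i))$, the left side is $1-\sum_i m_i^2\ge1-\max_i m_i$. ∎

The next lemma is a variant of a theorem of Glasner and Weiss [GW].

**Lemma 2.2.** *Let $\Gamma$ act by homeomorphisms on a compact metric space $(X,d)$. Let $(Y_n,m_n)$ be ergodic $\Gamma$-spaces, and let $p_n:Y_n\to X$ satisfy*
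$$\int d\big(p_n(gy),gp_n(y)\big)\,dm_n(y)\longrightarrow0\quad\text{for every }g\in\Gamma. \tag{2}$$
*If the laws $(p_n)_*m_n$ converge weakly to $\lambda$, then $\lambda$ is invariant and ergodic. In particular, weak limits of ergodic measures are ergodic.*

*Proof.* For $f\in C(X)$ we have $\|f\circ p_n\circ g-f\circ g\circ p_n\|_2\to0$. This gives invariance. Applying (1) to $f\circ p_n$ and passing to the limit gives
$$\mathrm{Var}_\lambda(f)\le C\sum_{s\in Q}\|f\circ s-f\|_{L^2(\lambda)}^2.$$
By density this holds for all $f\in L^2(\lambda)$, so invariant functions are constant. ∎

The third lemma is standard; see [AS, J].

**Lemma 2.3.** *Let $\Lambda$ have a finite subnormal series whose factors are finitely generated free groups or closed orientable hyperbolic surface groups. Let $Y$ be an ergodic $\Gamma$-space. Then every cocycle $c:\Gamma\times Y\to\Lambda$ has the form $c(g,y)=a(gy)a(y)^{-1}$ for some $a:Y\to\Lambda$.*

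*Proof.* By induction along the series, we may assume that $\Lambda$ is free or a surface group. It is then torsion-free and has the Haagerup property. That is, it has a unitary representation $\pi$ on a separable space $\mathcal H$ which has almost invariant unit vectors and whose coefficients vanish at infinity. The orbit of each unit vector is closed. Its stabilizer is finite, hence trivial.

Let $\Gamma$ act on $L^2(Y;\mathcal H)$ by $(gf)(gy)=\pi(c(g,y))f(y)$. By dominated convergence, the almost invariant vectors of $\pi$ give almost invariant constant functions. So there is a nonzero invariant $f$.

By ergodicity we may assume $\|f(y)\|=1$. The distance from $\pi(\Lambda)f(y)$ to each point of a countable dense subset of $\mathcal H$ is an invariant function of $y$, hence constant. Thus $f$ takes values in a single orbit. Writing $f(y)=\pi(a(y))v$ gives the result. ∎

## 3. Markings and discrete spectrum

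In §§3–6, $S$ is a closed connected oriented surface with a Riemannian distance $d$. The group $\Gamma$ acts through $G=\mathrm{Homeo}_0(S)$, the group of homeomorphisms isotopic to the identity. We use standard surface topology as in [FM].

Let $X_k\subset S^k$ be the space of $k$-tuples of distinct points, and fix $z\in X_k$. For $h,h'\in G$, write $h\sim h'$ if $h^{-1}h'$ is isotopic to the identity by an isotopy fixing each $z_i$. Put $\widehat X_k=G/\!\sim$. We call the class of $h$ a *marking* of the configuration $h(z)$.

The map $\widehat X_k\to X_k$, $[h]\mapsto h(z)$, is a regular covering. Its deck group, acting on the right, is
$$P_k=\ker\big(\mathrm{PMod}(S,z)\to\mathrm{Mod}(S)\big).$$
The left action of $G$ commutes with $P_k$. The quotient map $G\to\widehat X_k$ has continuous local sections through every point, obtained by moving the marked points inside small disjoint discs.

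By the Birman exact sequence, the kernel of the forgetful map $P_k\to P_{k-1}$ is $\pi_1(S\setminus\{z_1,\dots,z_{k-1}\})$ when this surface has negative Euler characteristic. In the remaining cases the kernel is trivial. So Lemma 2.3 applies to $P_k$.

**Lemma 3.1.** *Let $Y$ be an ergodic $\Gamma$-space. Every equivariant map $x:Y\to X_k$ has an equivariant lift $\sigma:Y\to\widehat X_k$. Any two such lifts differ by a constant element of $P_k$.*

*Proof.* Choose a measurable lift $\sigma_0$, and define a cocycle by $g\sigma_0(y)=\sigma_0(gy)c(g,y)$. With $a$ as in Lemma 2.3, the lift $\sigma(y)=\sigma_0(y)a(y)$ is equivariant. Two equivariant lifts differ by an invariant function $Y\to P_k$, which is constant. ∎

Put $\ell=2\,\mathrm{genus}(S)+5$.

**Lemma 3.2.** *Let $(\nu_y)$ be a measurable family of probability measures on $S$, indexed by a probability space $(Y,m)$. Suppose that $\lambda=\int\nu_y^{\otimes \ell}\,dm(y)$ is invariant and ergodic for the diagonal action of $\Gamma$ on $S^\ell$. Then almost every $\nu_y$ is a point mass.*

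*Proof.* The invariant set $\{x_1=x_2\}$ has $\lambda$-measure $0$ or $1$. Measure $1$ gives the conclusion, so suppose the measure is $0$. Since $\lambda$ is symmetric in the coordinates, it is carried by $X_\ell$. Lemma 3.1 gives an equivariant section $\sigma:(X_\ell,\lambda)\to\widehat X_\ell$.

Let $\tau$ interchange the first two coordinates, and choose $t\in G$ with $t(z)=\tau z$. Then $x\mapsto\sigma(\tau x)t$ is another equivariant section. By uniqueness,
$$\sigma(\tau x)=\sigma(x)w,$$
where $w$ is a fixed orientation-preserving mapping class that interchanges $z_1,z_2$ and fixes the other marked points. Applying this identity twice gives $w^2=1$.

By Nielsen realization for finite cyclic groups [FM, Theorem 7.1], $w$ is represented by a conformal involution for some complex structure on $S$. This involution has at least $\ell-2=2\,\mathrm{genus}(S)+3$ fixed points. The Riemann–Hurwitz formula allows at most $2\,\mathrm{genus}(S)+2$, a contradiction. ∎

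We can now extend Zimmer's discrete spectrum theorem to homeomorphisms. No assumption on supports is needed here. For related uses of property (T), see [IT].

**Proposition 3.3.** *Let $\nu$ be an ergodic invariant probability measure on $S$. There are a compact metrizable group $K$, a homomorphism $\Gamma\to K$ with dense image, and an equivariant map $p:K\to S$ sending Haar measure to $\nu$.*

*Proof.* The finite-dimensional invariant subspaces of $L^2(\nu)$ span the $L^2$ space of a factor, the Kronecker factor. By Mackey's theorem [Ma], this factor has the form $K/H$, where $K$ is compact metrizable and $\Gamma\to K$ has dense image. Let $\nu_b$ be the conditional measure of $\nu$ over $bH$, so that $g_*\nu_b=\nu_{gb}$. For $a\in K^\ell$ put
$$\lambda_a=\int_K\nu_{ba_1}\otimes\cdots\otimes\nu_{ba_\ell}\,db.$$
This measure depends continuously on $a$. To see this, test it against a product of continuous functions and use continuity of translation in $L^1(K)$.

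The orthogonal complement of $L^2(K/H)$ in $L^2(\nu)$ has no finite-dimensional subrepresentation. Its tensor product with any unitary representation therefore has no nonzero invariant vector. Hence the $\Gamma$-invariant functions in $L^2(\nu^{\otimes\ell})$ are exactly the functions on $(K/H)^\ell$ invariant under the diagonal action of $K$.

It follows that the conditional expectation of $f\in C(S^\ell)$ on the invariant $\sigma$-algebra, at a point over $(a_1H,\dots,a_\ell H)$, is $\int f\,d\lambda_a$. So the $\lambda_a$ are the ergodic components of $\nu^{\otimes\ell}$, and $\lambda_a$ is ergodic for almost every $a$.

By continuity and Lemma 2.2, $\lambda_{(e,\dots,e)}$ is ergodic. Lemma 3.2 now gives $\nu_b=\delta_{p(b)}$, and $p$ is the required map. ∎

## 4. The space of equivariant maps

From now on, assume that $\Gamma$ preserves a probability measure of full support.

By ergodic decomposition, there are ergodic measures $\nu_1,\nu_2,\dots$ such that each nonempty open set has positive measure for some $\nu_j$. Let $K_j$ be given by Proposition 3.3 for $\nu_j$. Let $B$ be the closure of the image of $\Gamma$ in $\prod_jK_j$, with Haar probability measure $m$. Left translation makes $B$ an ergodic $\Gamma$-space, and each $\nu_j$ is the law of an equivariant map $B\to S$.

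Let $L$ be the separable metric space of measurable maps $B\to S$, modulo null sets, with distance
$$D(p,q)=\int_B d(p(b),q(b))\,dm(b).$$
Let $M\subset L$ be the set of equivariant maps. Right translation,
$$(R_ap)(b)=p(ba),$$
is a continuous isometric action of $B$ on $L$ preserving $M$. By ergodicity,
$$\text{distinct }p,q\in M\text{ satisfy }p(b)\ne q(b)\text{ for almost every }b. \tag{3}$$

**Lemma 4.1.** *Every sequence $p_n\in L$ satisfying (2) has a subsequence converging to a point of $M$. In particular, $M$ is compact.*

*Proof.* Pass to a subsequence along which the laws of $(b,p_n(b))$ converge on $B\times S$. Write the limit as $\int\delta_b\otimes\theta_b\,dm(b)$. For each $f\in C(S)$, the functions $f\circ p_n$ then converge weak-$*$ in $L^\infty(B)$ to $b\mapsto\int f\,d\theta_b$.

Consider the joint law of $(p_{n_1},\dots,p_{n_\ell})$, and let $n_\ell,\dots,n_1$ tend to infinity one after another. The iterated limit is $\lambda=\int\theta_b^{\otimes\ell}\,dm(b)$. The weak topology on probability measures is metrizable, so $\lambda$ is also the limit of a single sequence of such laws in which all indices tend to infinity.

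By Lemma 2.2, $\lambda$ is invariant and ergodic. By Lemma 3.2, $\theta_b=\delta_{p(b)}$ for some $p\in L$. Weak convergence of both $f\circ p_n$ and $|f|^2\circ p_n$ now gives $f\circ p_n\to f\circ p$ in $L^2$, for every $f\in C(S)$. Hence $D(p_n,p)\to0$. By (2), $p$ is equivariant. ∎

**Lemma 4.2.** *There is a dense sequence $q_1,q_2,\dots$ of distinct points of $M$ such that $\{q_i(b):i\ge1\}$ is dense in $S$ for almost every $b$.*

*Proof.* Choose a countable dense set $F\subset M$ which contains a map of law $\nu_j$ for each $j$ and is invariant under $R_g$ for all $g\in\Gamma$. For a nonempty open $U\subset S$, the set
$$\{b:q(b)\in U\text{ for some }q\in F\}$$
has positive measure and is invariant under right translation by a dense subgroup of $B$. It is therefore conull. Letting $U$ range over a countable base proves that the values are almost surely dense. In particular $F$ is infinite, and we enumerate it. ∎

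## 5. Almost equivariant homeomorphisms

Let $k\ge3$ and $z\in X_k$. Fix a complete hyperbolic metric of finite area on $S\setminus z$. A *geodesic triangulation* is a simplicial triangulation of $S$ with vertex set $z$ whose open edges are geodesics for this metric. We use two standard facts.

- Every triangulation with vertex set $z$ is isotopic, relative to $z$, to a geodesic one.
- Geodesic arcs between punctures minimize intersections in their isotopy classes relative to $z$.

Call $h\in G$ *$\eta$-straight* if there is a geodesic triangulation such that $\mathrm{diam}_d\,h(\Delta)<\eta$ for each closed triangle $\Delta$. This is an open condition on $h$.

**Lemma 5.1.** *For every $\eta>0$ there is $\rho>0$, independent of $k$ and $z$, such that every marking of a $\rho$-dense configuration has an $\eta$-straight representative.*

*Proof.* Fix a triangulation of $S$ of mesh less than $\eta/2$. If a configuration $x$ is sufficiently dense, a homeomorphism moving points by less than $\eta/4$ takes all vertices into $x$. Insert the remaining points of $x$ by stellar subdivisions. This gives a triangulation $T$ of mesh less than $\eta$ with vertex set exactly $x$.

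Suppose $h(z)=x$. Choose $f$, isotopic to the identity relative to $z$, which takes a geodesic triangulation to $h^{-1}T$. Then $hf\sim h$, and $hf$ is $\eta$-straight. ∎

The next lemma turns information about isotopy classes into a uniform estimate.

**Lemma 5.2.** *If $h$ is $\eta$-straight, $h'$ is $\eta'$-straight and $h\sim h'$, then $d(h(u),h'(u))<\eta+\eta'$ for every $u\in S$.*

*Proof.* Choose closed triangles $\Delta,\Delta'$ containing $u$, one from each of the two geodesic triangulations. It suffices to show that $h(\Delta)$ meets $h'(\Delta')$. This is clear if $\Delta$ and $\Delta'$ share a vertex, since $h$ and $h'$ agree on $z$.

Suppose they share no vertex. Then their boundaries meet. Otherwise each boundary, being connected and containing a vertex outside the other triangle, would miss the other triangle. The set $\Delta\cap\Delta'$ would then be a nonempty proper open and closed subset of $S$.

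Thus an edge $e$ of $\Delta$ crosses an edge $e'$ of $\Delta'$. The arc $h^{-1}h'(e')$ is isotopic to $e'$ relative to $z$, so it also meets $e$. Hence $h(e)\cap h'(e')\ne\emptyset$. ∎

**Proposition 5.3.** *There are measurable maps $B\to G$, $b\mapsto h^n_b$, and integers $k_n\to\infty$ with the following properties.*

1. *For every $g\in\Gamma$, the function $b\mapsto\sup_{u\in S}d\big(gh^n_b(u),h^n_{gb}(u)\big)$ tends to $0$ in measure as $n\to\infty$.*
2. *For each $i\le k_n$ there is $z^n_i\in S$ with $h^n_b(z^n_i)=q_i(b)$ for almost every $b$.*

*Proof.* By (3), the map $x^k(b)=(q_1(b),\dots,q_k(b))$ takes values in $X_k$. By Lemmas 4.2 and 5.1, we can choose $k_n\ge n+3$ and a set $E_n\subset B$ of measure less than $1/n$ such that, for $b\notin E_n$, every marking of $x^{k_n}(b)$ has a $(1/n)$-straight representative.

Let $\sigma_n$ be an equivariant lift of $x^{k_n}$, given by Lemma 3.1. Straightness is an open condition, and $G\to\widehat X_{k_n}$ has local sections through every point. So there is a Borel section which selects a $(1/n)$-straight representative whenever one exists. Let $h^n_b$ be the selected representative of $\sigma_n(b)$. Property 2 holds by construction.

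Equivariance of $\sigma_n$ says that $gh^n_b\sim h^n_{gb}$. Suppose $b,gb\notin E_n$. Then $h^n_{gb}$ is $(1/n)$-straight. By uniform continuity of $g$, the map $gh^n_b$ is $\eta_n(g)$-straight, where $\eta_n(g)\to0$ does not depend on $b$. Lemma 5.2 gives property 1. ∎

Define $\psi_n:S\to L$ by $\psi_n(u)(b)=h^n_b(u)$. This map is continuous and injective. Hence $\Sigma_n=\psi_n(S)$ is homeomorphic to $S$, and
$$d_n(u,v)=D(\psi_nu,\psi_nv)=\int_Bd(h^n_bu,h^n_bv)\,dm(b)$$
is a metric inducing the usual topology on $S$. Property 1 and Lemma 4.1 give:
$$\text{if }n_j\to\infty\text{ and }u_j\in S,\text{ then a subsequence of }\psi_{n_j}(u_j)\text{ converges to a point of }M. \tag{4}$$
Also $\Sigma_n$ contains $q_1,\dots,q_{k_n}$. Therefore $M\cup\bigcup_n\Sigma_n$ is compact, and $\Sigma_n\to M$ in the Hausdorff metric.

## 6. The space $M$ is a surface

We use the theorem of Whyburn [Wh] (for spheres) and Begle [Be] that a nondegenerate $1$-regular limit of closed orientable surfaces is a closed surface. We need only the following special case.

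**Theorem (Whyburn, Begle).** *Let $\Sigma_n$ be homeomorphic copies of a closed connected orientable surface in a compact metric space. Suppose they converge in the Hausdorff metric to a compact set $M$ with more than one point. Suppose also that for each $\varepsilon>0$ there is $\delta>0$ such that, for all large $n$, every subset of $\Sigma_n$ of diameter less than $\delta$ lies in a closed disc in $\Sigma_n$ of diameter less than $\varepsilon$. Then $M$ is a closed connected surface.*

The rest of this section verifies the disc condition.

**Lemma 6.1.** *Given $\varepsilon,\beta>0$, there is $r>0$ such that, for all large $n$ and all $u,w\in S$,*
$$d_n(u,w)\ge\varepsilon\quad\Longrightarrow\quad m\{b:d(h^n_bu,h^n_bw)\le r\}<\beta.$$

*Proof.* Otherwise there are counterexamples $u_j,w_j$ with $n_j\to\infty$ and $r=1/j$. By (4), we may assume that $\psi_{n_j}(u_j)\to p$ and $\psi_{n_j}(w_j)\to q$, with $p,q\in M$. Then $D(p,q)\ge\varepsilon$, while $m\{b:d(p(b),q(b))\le t\}\ge\beta$ for every $t>0$. This contradicts (3). ∎

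Let
$$\mathcal X=\{(u,v,w,w')\in S^4:\ w\ne w',\ \{u,v\}\cap\{w,w'\}=\emptyset\}.$$
We allow $u=v$. For $\xi=(u,v,w,w')\in\mathcal X$, let $\Pi(\xi)$ be the countable set of homotopy classes of paths from $u$ to $v$ in $S\setminus\{w,w'\}$.

These sets form a covering space $\Pi\to\mathcal X$. Local trivializations are obtained by moving $w,w'$ with homeomorphisms supported in small discs and adding short paths at the endpoints. Every homeomorphism of $S$ acts on this covering.

**Lemma 6.2.** *For each $\varepsilon>0$ there is $\delta=\delta(\varepsilon)\in(0,\varepsilon)$ such that, for all large $n$, the covering $\Pi$ has a continuous section $c$ over*
$$\mathcal U_n=\{\xi\in\mathcal X:\ d_n(u,v)<\delta,\ d_n(u,w)>\varepsilon,\ d_n(u,w')>\varepsilon\}.$$
*Moreover, the homotopy class of $c(u,v,w,w')$ as a path in $S$ does not depend on $w,w'$.*

*Proof.* **Constants.** Choose $\beta>0$ with $3\beta<1/2$ and $14C|Q|\beta<1/2$. Take $r$ from Lemma 6.1, smaller than the injectivity radius of $(S,d)$. Choose $0<t<r$ such that $d(x,y)<t$ implies $d(sx,sy)<r/2$ for all $s\in Q$. Put $\delta=\min(\beta t,\varepsilon/2)$.

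Write $h_b=h^n_b$. Take $n$ so large that Lemma 6.1 applies and that, for each $s\in Q$,
$$\sup_{y\in S} d(sh_by,h_{sb}y)<r/4 \tag{5}$$
outside a set of $b$ of measure less than $\beta$.

**A random path class.** Fix $\xi\in\mathcal U_n$. Call $b$ *good* if
$$d(h_bu,h_bv)<t,\qquad d(h_bu,h_bw)>r,\qquad d(h_bu,h_bw')>r.$$
By Markov's inequality and Lemma 6.1, the remaining $b$ have measure at most $3\beta$.

For good $b$, let $I_b$ be the shortest $d$-geodesic from $h_bu$ to $h_bv$, and put
$$c_b(\xi)=[h_b^{-1}I_b]\in\Pi(\xi).$$
For other $b$, put $c_b(\xi)=*$, an extra symbol. This is measurable in $b$, because the class is locally constant as a function of the homeomorphism wherever the three inequalities hold.

**Almost invariance.** Suppose that $b$ and $sb$ are good and that (5) holds. Then $f=h_{sb}h_b^{-1}$ is within $r/4$ of $s$. For $y\in I_b$ we get
$$d(fy,h_{sb}u)\le d(fy,sy)+d(sy,sh_bu)+d(sh_bu,h_{sb}u)<r.$$
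So $f(I_b)$ and $I_{sb}$ have the same endpoints and lie in the open $r$-ball about $h_{sb}u$. This ball is a disc missing $h_{sb}w$ and $h_{sb}w'$. Applying $h_{sb}^{-1}$ gives $c_b(\xi)=c_{sb}(\xi)$. Hence
$$m\{b:c_{sb}(\xi)\ne c_b(\xi)\}\le7\beta.$$

By Lemma 2.1, the function $b\mapsto c_b(\xi)$ takes one value on a set of measure greater than $1/2$. This value is not $*$, since $3\beta<1/2$. Define $c(\xi)$ to be this value.

**Continuity.** Let $\xi_i\to\xi$ in $\mathcal U_n$, and trivialize $\Pi$ near $\xi$. For a fixed $b$, goodness is an open condition on $\xi$, and $c_b$ is a continuous section where $b$ is good. So each $b$ with $c_b(\xi)=c(\xi)$ satisfies $c_b(\xi_i)=c(\xi)$ for all large $i$. By Fatou's lemma, $m\{b:c_b(\xi_i)=c(\xi)\}>1/2$ for large $i$. Thus $c(\xi_i)=c(\xi)$ for large $i$.

**Independence of $w,w'$.** Take two quadruples with the same $u,v$. The two sets of measure greater than $1/2$ defining their values of $c$ have a common element $b$. Both values are represented by the path $h_b^{-1}I_b$. ∎

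**Lemma 6.3.** *Let $\varepsilon$, $\delta$ and $n$ be as in Lemma 6.2. For $u\in S$ put*
$$V=\{y:d_n(u,y)<\delta\},\qquad A=\{y:d_n(u,y)\le\varepsilon\}.$$

*(a) For distinct $w,w'\notin A$, every loop in $V$ is null-homotopic in $S\setminus\{w,w'\}$.*

*(b) $V$ lies in the connected component of $A$ containing $u$.*

*Proof.* (a) Keep $u,w,w'$ fixed and let $v$ run around a loop $\alpha$ in $V$. The monodromy of $\Pi$ appends $\alpha$ to each path. It fixes the value of the section $c$, so $\alpha$ is trivial.

(b) Suppose that $v\in V$ lies in another component of $A$. Since $A$ is compact, it is a disjoint union of compact sets $A_0\ni u$ and $A_1\ni v$. Take a smooth function equal to $0$ on $A_0$ and $1$ on $A_1$, and a regular value in $(0,1)$. The level set is a finite union of simple closed curves disjoint from $A$. Every path from $u$ to $v$ has odd intersection number with this union.

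The class of $c(u,v,w,w')$ in $S$ does not depend on $w,w'\notin A$. So one of these curves, $\gamma$, has odd intersection number with that class.

Choose $w'\notin A\cup\gamma$, and let $w$ run once around $\gamma$. This is a loop in $\mathcal U_n$. Its monodromy is the point-push of $w$ along $\gamma$. That map is the product of opposite Dehn twists about the boundary curves $\gamma',\gamma''$ of a thin annulus around $\gamma$.

Both $\gamma'$ and $\gamma''$ have odd intersection number with $c$. The monodromy therefore changes the class of $c$ in
$$H_1(S\setminus\{w,w'\},\{u,v\};\mathbb Z/2)$$
by $[\gamma']+[\gamma'']$, which is the class of a small circle about $w$. This class is nonzero, since the circle crosses an arc from $w$ to $w'$ once. But the monodromy fixes the value of the section $c$, a contradiction. ∎

**Proposition 6.4.** *$M$ is a closed connected surface.*

*Proof.* By Lemma 4.2, $M$ has more than one point. Let $0<\varepsilon<\mathrm{diam}(M)/3$. Put $\delta_1=\delta(\varepsilon)$ and $\delta_2=\delta(\delta_1/2)$. Let $n$ be large and $u\in S$. All balls below are centred at $u$ and taken in the metric $d_n$.

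By Lemma 6.3(b), the open $\delta_2$-ball lies in a compact connected subset of the closed $(\delta_1/2)$-ball. Hence it lies in a compact connected subsurface $W$ of the open $\delta_1$-ball.

Let $A$ be the closed $\varepsilon$-ball. For large $n$ we have $\mathrm{diam}\,\Sigma_n>2\varepsilon$, so we can fix $w\notin A$. Let $J$ be a boundary curve of $W$. For every $w'\notin A\cup\{w\}$, Lemma 6.3(a) shows that $J$ is null-homotopic in $S\setminus\{w,w'\}$, so it bounds a disc there. But $J$ bounds at most one disc missing $w$. This disc, $D_J$, is therefore independent of $w'$, and so lies in $A$.

Some $D_J$ contains $W$. Otherwise each $D_J$ would lie on the side of $J$ opposite to $W$. The set $W\cup\bigcup_JD_J$ would then be open and closed in $S$ while missing $w$.

Thus the open $\delta_2$-ball lies in a closed disc of diameter at most $2\varepsilon$. The Whyburn–Begle theorem applies. ∎

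## 7. Proofs of the main results

We use two more published results.

- A compact group acting continuously and faithfully on a connected surface is a Lie group. This is classical [MZ], and it also follows from [Pa] by taking the product with a circle.
- A countable subgroup of $\mathrm{SO}(3)$ with property (T) is finite [Z1]. Indeed, its preimage in $\mathrm{SU}(2)$ has both property (T) and, by [GHW], the Haagerup property.

*Proof of Theorem A.* Property (T) passes to finite-index subgroups, so we may assume that $\Gamma$ acts through $\mathrm{Homeo}_0(S)$. If $S$ is nonorientable, lift the measure and the action to the orientation cover, using the orientation-preserving lifts. These lifts are again isotopic to the identity. We are now in the setting of §§3–6.

The compact group $B$ acts on the surface $M$ by right translation. Let $B_0$ be the kernel. Then $K=B/B_0$ is a compact Lie group, and a finite-index subgroup of $\Gamma$ maps densely into its identity component $K^\circ$.

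Suppose that $K^\circ$ is nontrivial. It then has an orbit in $M$ which is a closed manifold of dimension one or two. It acts on this orbit through a nontrivial compact connected group of isometries of a homogeneous Riemannian metric. Such a group has dimension at most three. Hence $K^\circ$ surjects onto the circle or onto $\mathrm{SO}(3)$. Neither contains a countable dense subgroup with property (T), so we have a contradiction.

Thus $K$ is finite, and $B_0$ is an open normal subgroup of $B$. Every $p\in M$ is invariant under right translation by $B_0$, so it is almost everywhere constant on each coset of $B_0$.

The preimage $\Gamma_0$ of $B_0$ has finite index in $\Gamma$ and preserves each coset. For $g\in\Gamma_0$ and almost every $b$, we get
$$g\,q_i(b)=q_i(gb)=q_i(b)\qquad\text{for all }i.$$
By Lemma 4.2, $g$ fixes a dense subset of $S$. So $\Gamma_0$ acts trivially. ∎

*Proof of Corollary B.* Collapse each boundary circle to a point, and pass to the orientation cover if necessary. These operations do not change the kernel of the action, and there is still an invariant probability measure of full support. So we may assume that $S$ is closed and orientable. By Theorem A, it suffices to check that $\Gamma$ has property (T) and finite image in $\mathrm{Mod}(S)$.

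In case 1, $\Gamma$ has property (T) [BHV]. A finite-index subgroup is generated by finitely many commuting irreducible higher-rank lattices. Every homomorphism from such a lattice to $\mathrm{Mod}(S)$ has finite image, by Farb–Masur [FMa], building on Kaimanovich–Masur [KM].

In case 2, recall that subgroups of free groups with property (T) are trivial. In genus zero and one, $\mathrm{Mod}(S)$ is finite or virtually free. In genus two, the orientation-preserving mapping class group modulo the hyperelliptic involution is the mapping class group of the sphere with six marked points, by the Birman–Hilden theorem [FM]. The pure subgroup of the latter has finite index and, as in §3, a finite series with free factors. So in each case every subgroup of $\mathrm{Mod}(S)$ with property (T) is finite. ∎
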